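\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\id}{{\rm id}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ww}{{\textstyle\bigwedge}}
\renewcommand{\cong}{\simeq}

\begin{document}

\title[]{Integral Hodge classes on products of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We prove the integral Hodge conjecture away from the prime two for products of two complex abelian surfaces that are not both of CM type and of Picard number two.
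\end{abstract}

\maketitle

The integral Hodge conjecture holds for abelian varieties of dimension at most three \cite{Gr} and for one-cycles on products of Jacobians \cite{BdGF}. It fails for the very general principally polarized abelian fourfold \cite{EGFS}, and also for some products of two Enriques surfaces \cite{Di}. So it is natural to ask what happens for the product of two abelian surfaces $A$ and $B$.

With rational coefficients the Hodge conjecture is known for $A\times B$, see \cite{RM}. The interesting classes are the morphisms of Hodge structures $H^2(A)\to H^2(B)$, and these are accounted for by divisors and isogenies. This argument, however, introduces denominators that depend on the pair $(A,B)$ and involve arbitrarily large primes. For instance, if an isogeny $f\colon B\to A$ has kernel $\ZZ/p\times\ZZ/p\times\ZZ/p^2$, then $f^*$ is divisible by $p$ on $H^2$. Its restriction to the transcendental lattice can be more divisible still. We show that odd denominators can be avoided.

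\begin{thm}\label{thm:main}
Let $A$ and $B$ be complex abelian surfaces.
\begin{enumerate}
\item[{\rm (i)}] Assume that $A$ is not of CM type or that $\rho(A)\neq2$. Then every integral Hodge class on $A\times B$, of any degree, is a $\ZZ[1/2]$-linear combination of classes of subvarieties.
\item[{\rm (ii)}] If $A$ is principally polarized and $\rho(A)=1$, then the integral Hodge conjecture holds for $A\times B$.
\end{enumerate}
\end{thm}

This falls short of a complete answer in two respects: the prime two is settled only in the situation of (ii), and countably many isogeny classes are excluded in (i).

The proof factors a Hodge class through a chain of twisted abelian surfaces. The use of twisted sheaves for such purposes goes back to Mukai \cite{Mu}. Buskin \cite{Bu} and Huybrechts \cite{Hu} factor rational Hodge isometries of K3 surfaces into cyclic ones, and Li and Zou \cite{LZ} treat abelian surfaces in the same spirit. Those arguments work with rational cycles. We use similitudes of prime multiplier in place of isometries, because they compose without loss of integrality.

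\section{From similitudes to algebraic cycles}

A cohomology class is \emph{algebraic} if it is the class of a cycle with integral coefficients, and \emph{algebraic away from two} if this holds after multiplication by a power of two. For a surface $S$ we let $T(S)\coloneqq\NS(S)^\perp\subset H^2(S,\ZZ)$.

All lattices are even, $q(x)\coloneqq(x.x)/2$, and $U$ is the hyperbolic plane with its standard basis $e,e'$. Recall that an even unimodular lattice of signature $(n,n)$ is isomorphic to $U^n$. A \emph{similitude} of multiplier $\mu>0$ is a linear map $\psi\colon M\to M'$ between lattices of the same rank with $q\circ\psi=\mu\cdot q$. If $M$ and $M'$ are unimodular, the adjoint $\psi^\dagger=\mu\cdot\psi^{-1}$ is again an integral similitude of multiplier $\mu$.

\subsection{} The K\"unneth components of an integral Hodge class on $A\times B$ are integral Hodge classes and can be dealt with separately. Those with a factor $H^0$ or $H^4$ are algebraic by the Lefschetz $(1,1)$-theorem. The odd components are handled by the Fourier transform, as in \cite{BdGF}.

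\begin{lem}\label{lem:odd}
Hodge classes in $H^i(A,\ZZ)\otimes H^j(B,\ZZ)$ with $i,j\in\{1,3\}$ are algebraic away from two. If $A$ is principally polarized, they are algebraic.
\end{lem}

\begin{proof}
The general principally polarized abelian fourfold $(X,\Theta)$ is a Prym variety \cite{BePrym}, and its Abel--Prym curve has class $2\cdot\Theta^3/3!$, see \cite[Ch.\ 12]{BL}. By specialization, $\Theta^3/3$ is algebraic on all principally polarized abelian fourfolds. Since every polarization is the pull-back of a principal one under an isogeny, this holds for every ample class $\Theta$ on an abelian fourfold.

Let $P$ be the class of the Poincar\'e bundle on $\hat A\times A$ and choose a divisor class $h$ such that $P+3h$ is ample. Then
$$P^3/3=(P+3h)^3/3-3P^2h-9Ph^2-9h^3$$
is algebraic. The correspondence $P^3/3!$ induces an isomorphism $H^1(\hat A,\ZZ)\cong H^3(A,\ZZ)$, see \cite{BeF}, and we have just shown that it is algebraic away from two. The same applies to $B$. This reduces the first assertion to the case $i=j=1$, which concerns divisors.

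If $\theta$ is a principal polarization on $A$, cup product with $\theta$ is an isomorphism $H^1(A,\ZZ)\cong H^3(A,\ZZ)$. So we may assume $i=1$, and only $j=3$ needs an argument. A Hodge class in $H^1(A,\ZZ)\otimes H^3(B,\ZZ)\cong\Hom(H_1(A,\ZZ),H_1(B,\ZZ))$ is given by a homomorphism $f\colon A\to B$. It equals $(\id\times f)_*\delta$, where $\delta\in H^1(A,\ZZ)\otimes H^3(A,\ZZ)$ corresponds to the identity. Finally, $\delta$ is the product of a divisor class with the pull-back of $\theta$ from the second factor.
\end{proof}

It remains to consider Hodge classes in $H^2(A,\ZZ)\otimes H^2(B,\ZZ)$, which we view as morphisms of Hodge structures
$$\varphi\colon H^2(A,\ZZ)\to H^2(B,\ZZ).$$
If $\varphi$ vanishes on $T(A)$, it lies in $\NS(A)_\QQ\otimes\NS(B)_\QQ$. As the N\'eron--Severi groups are primitive sublattices, it then lies in $\NS(A)\otimes\NS(B)$ and is algebraic. Thus, only the restriction $\varphi_T\colon T(A)\to T(B)$ matters.

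\begin{lem}\label{lem:sim}
Under the assumption of Theorem \ref{thm:main} {\rm (i)}, either $\varphi_T=0$ or $\varphi_T$ is a similitude. In the latter case, $\varphi^\dagger\circ\varphi$ acts on $T(A)$ as the multiplier $\mu$, which is an integer.
\end{lem}

\begin{proof}
The rational Hodge structures $T(A)_\QQ$ and $T(B)_\QQ$ are irreducible, so a non-zero $\varphi_T$ is rationally bijective. By \cite{Za}, the endomorphism algebra $E$ of $T(A)_\QQ$ is a totally real field or a CM field, on which the adjoint is complex conjugation. In the first case $\dim_ET(A)_\QQ\geq3$ by \cite[Lem.\ 3.2]{vG}, and $\rk\,T(A)\leq5$ forces $E=\QQ$. In the second case $[E:\QQ]$ is two or four. Degree four implies that $\rho(A)=2$ and that the Hodge group of $A$ is commutative, which is excluded. Hence, the self-adjoint element $\varphi^\dagger\circ\varphi|_{T(A)}\in E$ is a rational number $\mu$. It is an integer, for it preserves $T(A)$, and it is positive, for $(\sigma.\bar\sigma)>0$ for every non-zero holomorphic two-form $\sigma$.
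\end{proof}

\subsection{} There is no reason for $\varphi_T$ to extend to a similitude of the lattices $H^2\cong U^3$. One additional hyperbolic plane provides enough room.

Let us call $M$ a \emph{Mukai lattice} if $M\cong U^4$ is endowed with a Hodge structure of K3 type such that the transcendental lattice $T(M)$ is non-degenerate with exactly two positive directions and $T(M)^\perp$ contains a non-zero isotropic vector. These two conditions are invariant under rational Hodge similitudes.

\begin{lem}\label{lem:dil}
Assume that $\varphi_T$ is a similitude. Then there exist Mukai lattices $M$ and $M'$ with $T(M)=T(A)$ and $T(M')=T(B)$, and a similitude $\psi\colon M\to M'$ extending $\varphi_T$.
\end{lem}

\begin{proof}
Write $T\coloneqq T(A)$ and $T'\coloneqq T(B)$. It is enough to find primitive embeddings of $T$ and $T'$ into $U^4$ and an extension $\psi$. Indeed, the orthogonal complements can then be declared to be of type $(1,1)$, and by Witt cancellation $T^\perp_\QQ\cong\NS(A)_\QQ\oplus U_\QQ$ is isotropic.

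Suppose first that $t\coloneqq\rk\,T\leq4$. Use $\varphi_T$ to view $T$ as a subgroup of $T'$, so that the quadratic form of $T'$ becomes $\mu\cdot q$. Since $\varphi^\dagger(T')\subset T$, we have $\mu T'\subset T$. Choose a basis $x_1,\ldots,x_t$ of $T$ consisting of multiples of the vectors of a basis of $T'$, and define a bilinear form $\beta$ on $T_\QQ$ by
$$\beta(x_i,x_j)\coloneqq\begin{cases}(x_i.x_j)&\text{if }i<j,\\ q(x_i)&\text{if }i=j,\\ 0&\text{if }i>j.\end{cases}$$
Then $\beta(x,x)=q(x)$, the form $\beta$ is integral on $T$, and $\mu\cdot\beta$ is integral on $T'$. Endow $T\oplus T^*$ and $T'\oplus T'^*$ with the quadratic form $(x,\xi)\mapsto\xi(x)$, so that both are isomorphic to $U^t$. The maps
$$x\mapsto(x,\beta(x,-))~\text{ and }~x\mapsto(x,\mu\cdot\beta(x,-))$$
are primitive isometric embeddings of $T$ and $T'$. The map $(x,\xi)\mapsto(x,\mu\cdot\xi)$ is integral, because $\mu T'\subset T$. It is a similitude of multiplier $\mu$ and extends $\varphi_T$. To conclude, add $4-t$ copies of $U$ with the similitude $e\mapsto e$, $e'\mapsto\mu\cdot e'$.

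Now let $t=5$, write $\Lambda\coloneqq H^2(A,\ZZ)$, and fix a surjection $\ell\colon\Lambda\to\ZZ$ with kernel $T$. The integral quadratic form $\mu\cdot q-q\circ\varphi$ on $\Lambda$ has $T$ in its radical, so it equals $n\cdot\ell^2$ for some $n\in\ZZ$. Hence,
$$\varphi_1\colon\Lambda\to M'\coloneqq H^2(B,\ZZ)\oplus U,\quad x\mapsto\varphi(x)+\ell(x)\cdot(e+ne')$$
satisfies $q\circ\varphi_1=\mu\cdot q$ and agrees with $\varphi$ on $T$. Let $K\subset M'$ be the orthogonal complement of $\varphi_1(\Lambda)$. By Witt cancellation, $K_\QQ$ is a hyperbolic plane. The dual lattice $K^*$ is the orthogonal projection of $M'$ to $K_\QQ$, so its elements have the form
$$k=y-\mu^{-1}\varphi_1\varphi_1^\dagger(y)~\text{ with }~y\in M'.$$
One finds $\mu\cdot q(k)=\mu\cdot q(y)-q(\varphi_1^\dagger(y))\in\ZZ$. In other words, $\mu^{-1}q$ is integral on $\mu K^*$. Enlarge $\mu K^*$ to a lattice $K_0\subset K_\QQ$ that is maximal with this property. A maximal lattice in a hyperbolic plane is unimodular, so $(K_0,\mu^{-1}q)\cong U$ and $K_0^*=\mu^{-1}K_0$. Dualizing $\mu K^*\subset K_0$ yields $K_0\subset K$. Together with $\varphi_1$, this inclusion defines the similitude $\psi\colon M\coloneqq\Lambda\oplus U\to M'$.
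\end{proof}

\begin{lem}\label{lem:fac}
Every similitude $\psi\colon U^n\to U^n$ of multiplier $\mu>1$ is a composition of similitudes $U^n\to U^n$ of prime multiplier.
\end{lem}

\begin{proof}
View $\psi$ as an inclusion $(M,q)\subset(M',\mu\cdot q)$ and let $p$ be a prime dividing $\mu$. Then $\mu M'\subset M$ and $q(\mu M')\subset\mu\ZZ$. So the image of $\mu M'$ in the split quadratic space $M/pM$ is totally singular, i.e.\ $q$ vanishes on it. It is therefore contained in a totally singular subspace of dimension $n$. Let $W\subset M$ be the preimage of the latter. Then $M_1\coloneqq p^{-1}W$ contains $M$ with index $p^n$ and $p\cdot q$ is integral on it, so $(M_1,p\cdot q)\cong U^n$. For $x\in W$ and $y\in M'$ we have $(x.\mu y)\in p\ZZ$. As $M'$ is self-dual for $\mu\cdot q$, this shows $M_1\subset M'$. Conclude by induction on $\mu$.
\end{proof}

\subsection{}\label{sec:Klein} Next we recall the linear algebra behind Shioda's description of the periods of abelian surfaces \cite{Sh}. If $L$ is an oriented free $\ZZ$-module of rank four, then $\ww^2L\cong U^3$. Suppose that $\ww^2L$ carries a Hodge structure of K3 type with period $\sigma$. Since $(\sigma.\sigma)=0$, one can write $\sigma=z_1\wedge z_2$. Since $(\sigma.\bar\sigma)>0$, the plane $\langle z_1,z_2\rangle\subset L_\CC$ defines a complex torus $A$ with $H^1(A,\ZZ)=L$ and a Hodge isometry $H^2(A,\ZZ)\cong\ww^2L$. The torus is an abelian surface if there is an integral $(1,1)$-class of positive square.

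For a four-dimensional vector space $V$ over any field, the maximal totally singular subspaces of $\ww^2V$ form two families: the spaces $\ww^2H$, for hyperplanes $H\subset V$, and the spaces $v\wedge V$, for vectors $v\neq0$. A reflection exchanges the two families. The similitudes that preserve them are exactly the maps $c\cdot\ww^2u$, with $c$ a non-zero scalar and $u\in{\rm GL}(V)$.

Now let $A$ be an abelian surface, $L\coloneqq H^1(A,\ZZ)$, and let $\psi\colon H^2(A,\ZZ)\to\Lambda'\cong U^3$ be a Hodge similitude of prime multiplier $p$. The subgroup $I\coloneqq\psi^\dagger(\Lambda')\subset\ww^2L$ has index $p^3$, contains $p\ww^2L$, and satisfies $q(I)\subset p\ZZ$. So its image $\bar I\subset\ww^2(L/pL)$ is a maximal totally singular subspace.

\begin{lem}\label{lem:isog}
There exist an abelian surface $A'$ and a Hodge isometry $\Lambda'\cong H^2(A',\ZZ)$ with the following property. If $\bar I$ belongs to the first family, then $\psi=f_*$ for an isogeny $f\colon A\to A'$. If $\bar I$ belongs to the second, then $\psi=f^*$ for an isogeny $f\colon A'\to A$.
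\end{lem}

\begin{proof}
If $\bar I=\ww^2H$, let $L'\subset L$ be the preimage of $H$. It defines an isogeny $f\colon A\to A'$ of degree $p$ with $f^*H^2(A',\ZZ)=\ww^2L'=I$. Since $f^*$ and $\psi^\dagger$ have the same image and the same multiplier, they differ by a Hodge isometry $\Lambda'\cong H^2(A',\ZZ)$. Passing to adjoints gives $\psi=f_*$.

If $\bar I=v\wedge(L/pL)$ with $v\in L$, then $L'\coloneqq L+\ZZ\cdot v/p$ defines an isogeny $f\colon A'\to A$ of degree $p$. Here, $\ww^2L'=p^{-1}I=\psi^{-1}(\Lambda')$ inside $\ww^2L_\QQ$, and so $\psi=f^*$.
\end{proof}

\subsection{} To obtain a version of Lemma \ref{lem:isog} for $U^4$, we need Brauer classes. Let $S$ be an abelian or a projective K3 surface, or a blow-up of one. Then $\Br(S)\cong\Hom(T(S),\QQ/\ZZ)$, and the pull-back along a generically finite morphism $f$ corresponds to the composition with $f_*$. For $\alpha\in\Br(S)$ we denote by $T(S,\alpha)\subset T(S)$ its kernel.

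We use the following standard facts, see \cite[Sec.\ 1]{HS1} and \cite[Sec.\ 2]{Hu}. An object $\ke\in\Db(S\times S',\alpha^{-1}\boxtimes\alpha')$ has a twisted Chern character. We normalize it to be a rational algebraic class. It is then well defined up to a factor $\exp(D+D')$ with $D\in\NS(S)_\QQ$ and $D'\in\NS(S')_\QQ$, and it differs from the one in \cite{HS1} by the exponential of a B-field. The Mukai vector of $\ke$ acts on rational cohomology, compatibly with the convolution of kernels. Being algebraic, it restricts to a map
$$\tau(\ke)\colon T(S)_\QQ\to T(S')_\QQ.$$
This map is the component of $\ch_2(\ke)$ in $T(S)_\QQ\otimes T(S')_\QQ$ and does not depend on any choices. For example, if $f\colon S\to S'$ is generically finite and $f^*\alpha'=\alpha$, then the push-forward and the pull-back of twisted sheaves yield $\tau=f_*$ and $\tau=f^*$.

We say that a linear map $g\colon T(S,\alpha)_\QQ\to T(S',\alpha')_\QQ$ is \emph{derived} if $2^k\cdot g=\tau(\ke)$ for some $k\geq0$ and some $\ke\in\Db(S\times S',\alpha^{-1}\boxtimes\alpha')$. Compositions of derived maps are derived.

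The passage to Kummer surfaces in the next proof is as in \cite{St}.

\begin{lem}\label{lem:isom}
For twisted abelian surfaces $(A,\alpha)$ and $(A',\alpha')$, every Hodge isometry $g\colon T(A,\alpha)\cong T(A',\alpha')$ is derived.
\end{lem}

\begin{proof}
Let $b\colon\tilde A\to A$ be the blow-up of the two-torsion points and $\pi\colon\tilde A\to S$ the double cover of the Kummer surface. The map $\nu\coloneqq\pi_*b^*\colon T(A)\to T(S)$ is bijective, multiplies the form by two, and satisfies $b_*\pi^*\circ\nu=2\cdot\id$, cf.\ \cite{Mo}. The class $\gamma\coloneqq\alpha\circ\nu^{-1}\in\Br(S)$ satisfies $\pi^*\gamma=b^*\alpha$. Therefore, $\nu\colon T(A,\alpha)\to T(S,\gamma)$ and its inverse are derived. Doing the same for $A'$, we are reduced to showing that the induced Hodge isometry $T(S,\gamma)\cong T(S',\gamma')$ is derived.

These two lattices are the transcendental lattices of the twisted Hodge structures on $H^*(S,\ZZ)$ and $H^*(S',\ZZ)$, which are even unimodular of signature $(4,20)$. They have signature $(2,t-2)$ with $t\leq5$, so by \cite[Thm.\ 1.14.4]{Ni} their primitive embedding into such a lattice is unique up to isometry. Hence, our isometry extends to an isometry of the full twisted Hodge structures. Moreover, $T(S,\gamma)$ embeds primitively into the K3 lattice, so by uniqueness its orthogonal complement in $H^*(S,\ZZ)$ contains a copy of $U$. Composing with $-\id_U\oplus\id_{U^\perp}$ if necessary, we may assume that the extension preserves the orientation of the four positive directions. By \cite[Thm.\ 0.1]{HS2}, every such isometry is induced by a Fourier--Mukai equivalence $\Db(S,\gamma)\cong\Db(S',\gamma')$.
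\end{proof}

\begin{prop}\label{prop:step}
Let $\psi\colon M\to M'$ be a Hodge similitude of prime multiplier $p$ between Mukai lattices. Then there exist twisted abelian surfaces $(A,\alpha)$, $(A',\alpha')$ and Hodge isometries $T(M)\cong T(A,\alpha)$, $T(M')\cong T(A',\alpha')$ with respect to which $\psi|_{T(M)}$ is derived.
\end{prop}

\begin{proof}
Pick a primitive isotropic vector $w\in T(M)^\perp$. The lattice $\Lambda\coloneqq w^\perp/\ZZ w\cong U^3$ inherits a Hodge structure of K3 type with $T(\Lambda)_\QQ=T(M)_\QQ$. In particular, it contains a $(1,1)$-class of positive square. A lift of $x\in T(\Lambda)$ to $w^\perp\subset M$ can be written uniquely as $x_0+a\cdot w$ with $x_0\in T(M)_\QQ$ and $a\in\QQ$. Sending $x$ to the class of $a$ defines a homomorphism
$$\alpha\colon T(\Lambda)\to\QQ/\ZZ,$$
whose kernel is Hodge isometric to $T(M)$.

Write $\psi(w)=m\cdot w'$ with $w'\in M'$ primitive and $m>0$, and define $\Lambda'$ and $\alpha'$ by means of $w'$. From $m\cdot\psi^\dagger(w')=p\cdot w$ we deduce $m=1$ or $m=p$.

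If $m=1$, then $\psi$ induces a Hodge similitude $\bar\psi\colon\Lambda\to\Lambda'$ of multiplier $p$ with $\alpha'\circ\bar\psi=\alpha$ on $T(\Lambda)$. Choose an isometry $\Lambda\cong\ww^2L$. After composing it, if necessary, with the reflection that swaps $e$ and $e'$ in one summand $U$, the subspace $\bar I$ attached to $\bar\psi$ belongs to the first family. This choice identifies $\Lambda$ with $H^2(A,\ZZ)$ for an abelian surface $A$. By Lemma \ref{lem:isog}, we have $\Lambda'\cong H^2(A',\ZZ)$ and $\bar\psi=f_*$ for an isogeny $f\colon A\to A'$. The equation $\alpha'\circ f_*=\alpha$ says that $f^*\alpha'=\alpha$ in $\Br(A)$. Thus, both $f_*$ and $f^*$ are derived.

If $m=p$, then $\psi^\dagger(w')=w$ and the previous case applies to $\psi^\dagger$. It shows that $\psi^\dagger$ acts on the transcendental lattice as a twisted push-forward $f_*$. Then $\psi$ acts as the twisted pull-back $f^*$.
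\end{proof}

\subsection{} We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm (i)}]
By Lemmas \ref{lem:odd} and \ref{lem:sim}, it suffices to treat a class $\varphi$ for which $\varphi_T$ is a similitude. Extend $\varphi_T$ to $\psi\colon M\to M'$ by Lemma \ref{lem:dil}. According to Lemma \ref{lem:fac}, either $\psi$ is an isometry or it factors as
$$M=M_0\to M_1\to\cdots\to M_r=M'$$
into similitudes of prime multiplier. With the Hodge structures induced from $M$, all the $M_i$ are Mukai lattices. By Proposition \ref{prop:step}, each step is derived for a suitable choice of twisted surfaces at its two ends. The two twisted surfaces obtained for an intermediate $M_i$ may differ, but by Lemma \ref{lem:isom} the identity of $T(M_i)$ is a derived map between them. The same lemma links the two ends of the chain to the untwisted surfaces $A$ and $B$, and it covers the case of an isometry. Therefore,
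$$2^k\cdot\varphi_T=\tau(\ke)$$
for some $k$ and an untwisted complex $\ke\in\Db(A\times B)$.

The class $2\,\ch_2(\ke)={\rm c}_1(\ke)^2-2\,{\rm c}_2(\ke)$ is algebraic. Its component $z\in H^2(A,\ZZ)\otimes H^2(B,\ZZ)$ is algebraic away from two, because all its other K\"unneth components are. The Hodge class $2^{k+1}\cdot\varphi-z$ vanishes on $T(A)$ and is therefore algebraic. Hence, $\varphi$ is algebraic away from two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm (ii)}]
Again, we may assume that $\varphi_T$ is a similitude, say of multiplier $\mu$. Then $\NS(A)=\ZZ\theta$ with $q(\theta)=1$, and $\NS(B)=\ZZ\theta'$. By Witt's theorem, $\varphi_T$ extends to a rational similitude $\psi\colon H^2(A,\QQ)\to H^2(B,\QQ)$, which necessarily has the form $\psi=\varphi+k\cdot(\theta.-)\,\theta'$ with $k\in\QQ$. Pick $y\in H^2(B,\ZZ)$ with $(\theta'.y)=1$. Then $\psi^\dagger(y)=\varphi^\dagger(y)+k\cdot\theta$, and so
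$$\mu\cdot q(y)=q(\varphi^\dagger(y))+k\cdot(\varphi^\dagger(y).\theta)+k^2.$$
This is a monic equation for $k$ with integral coefficients. Thus, $k\in\ZZ$ and $\psi$ is integral. It suffices to show that $\psi$ is algebraic.

The reflection $x\mapsto x-(x.\theta)\,\theta$ is integral and acts trivially on $T(A)$. After composing with it if necessary, we may assume by Section \ref{sec:Klein} that $\psi=c\cdot\ww^2u$ for some $c\in\QQ^*$ and some isomorphism $u\colon H^1(A,\QQ)\cong H^1(B,\QQ)$. By Lemmas \ref{lem:fac} and \ref{lem:isog}, the map $\psi$ is a composition of pull-backs and push-forwards along isogenies, followed by a Hodge isometry $g\colon H^2(A',\ZZ)\cong H^2(B,\ZZ)$. All factors other than $g$ are of the form $c\cdot\ww^2u$, and hence so is $g$. In suitable integral bases the corresponding $u$ is diagonal, with entries $a_i\in\QQ_{>0}$. As $g$ is bijective, $c\cdot a_ia_j=\pm1$ for all $i\neq j$. So the $a_i$ are all equal and, after rescaling, $g=\pm\ww^2u$ for an integral isomorphism $u$. Since $g$ preserves $H^{2,0}$, the map $u$ preserves $H^{1,0}$ and comes from an isomorphism $B\cong A'$.

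Consequently, $\psi$ is the K\"unneth component in $H^2\otimes H^2$ of an algebraic correspondence. The other components of this correspondence are algebraic by Lemma \ref{lem:odd}, and hence so is $\psi$.
\end{proof}

\section{Consequences and open cases}

\subsection{} The Kummer surface $S$ of an abelian surface $A$ satisfies
$$H^2(S,\ZZ[1/2])\cong H^2(A,\ZZ[1/2])\oplus\ZZ[1/2]^{\oplus16},$$
where the second summand is spanned by the exceptional curves. The inclusions and projections are induced by correspondences with coefficients in $\ZZ[1/2]$. So Theorem \ref{thm:main} carries over to these K3 surfaces.

\begin{cor}
Let $A$ and $B$ be as in Theorem \ref{thm:main} {\rm (i)}, with Kummer surfaces $S$ and $S'$. Then all integral Hodge classes on $S\times S'$ and on $S\times B$ are algebraic away from two.\qed
\end{cor}

\subsection{} The assumption in Theorem \ref{thm:main} (i) was used only in Lemma \ref{lem:sim}. For arbitrary $A$ and $B$, the proof shows that the subgroup generated by the Hodge classes $\varphi$ with $\varphi_T$ a similitude consists of classes that are algebraic away from two. If the endomorphism field of $T(A)_\QQ$ is a quartic CM field, then $\varphi^\dagger\circ\varphi$ may act on $T(A)$ as an irrational element of its real quadratic subfield. We do not know whether all such $\varphi$ are algebraic away from two.

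\subsection{} The simplest test case at the prime two is the class $P^2/2$ on $\hat A\times A$, for a very general $(1,2)$-polarized abelian surface $A$. It induces a Hodge isometry $H^2(\hat A,\ZZ)\cong H^2(A,\ZZ)$ that exchanges the two families of Section \ref{sec:Klein}. The proof of Lemma \ref{lem:isom} pays for this exchange with the degree of the Kummer cover. We do not know whether $P^2/2$ is algebraic.

\end{document}
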